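\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Normal}{\trianglelefteq}
\newcommand{\Ints}{\mathbb Z}
\newcommand{\Field}{\mathbb F}
\newcommand{\Ent}{\mathbf H}
\newcommand{\calN}{\mathcal N}
\newcommand{\wreath}{\,\mathrm{wr}\,}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\stab}{stab}

\title[Permutation groups with bounded subdegrees]
{Permutation groups with bounded subdegrees and related finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
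Schlichting, and Bergman and Lenstra, proved that if all subdegrees of a
transitive group are at most $m$ then a point stabiliser $H$ is
commensurable with a normal subgroup $N$. We show that $N$ can be chosen
so that $|N:N\cap H|\,|H:N\cap H|\leq m^2$. This is best possible to within
a constant factor. The proof rests on an entropy inequality for finite
permutation groups, which has two further uses. The first is to bound orbit
lengths and base sizes in quasiprimitive groups. The second concerns groups
$G$ whose conjugacy classes have size at most $m$: we prove Wiegold's
conjecture $|G'|\leq m^{(1+\log_2 m)/2}$ for all sufficiently large $m$.
The classification of the finite simple groups is not used.
\end{abstract}

\maketitle

\section{Introduction}\label{s:1}

Following Smith's treatment \cite{Sm} of the primitive case, Neumann,
Praeger and Smith \cite{NPS} analysed the infinite permutation groups whose
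point stabilisers are finite and whose infinite normal subgroups are
transitive. One reason for an interest in finite stabilisers, as they point
out, is a theorem of Schlichting \cite{Sch} and of Bergman and Lenstra
\cite{BL}: the subdegrees of a transitive group are bounded precisely when a
point stabiliser is commensurable with a normal subgroup. So a group with
bounded subdegrees acquires finite stabilisers once suitable finite blocks
are collapsed. How large must those blocks and stabilisers be? Our main
purpose is to answer that question. The answer is strong enough to carry new
information about finite groups, for which the qualitative theorem is empty.

\bigskip
{\sc Notation, assumptions and terminology}.
\begin{itemize}
\item
Unless we say otherwise, $G$ is a group acting transitively on a finite or
infinite set $\Omega$, and $H$ is a point stabiliser. The action need not be
faithful, so $H$ may be any subgroup of $G$.
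\item
The {\it subdegrees\/} are the lengths $|H:H\cap H^g|$ of the $H$-orbits. We
assume that they are all at most the natural number $m$.
\item
For $N\Normal G$ we put
$$
\orb(N):=|N:N\cap H|,\qquad \stab(N):=|H:N\cap H|.
$$
The first is the length of the $N$-orbits, and the second is the order of a
stabiliser in the action of $G/N$ on the set of those orbits. If both are
finite then $N$ is {\it commensurable\/} with $H$.
\item
We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural
logarithm.
\end{itemize}

The following examples show some ways in which bounded subdegrees arise.

\begin{exa}
Let $G$ be a crystallographic group acting on the orbit of a point. Here $H$
is finite, and for $N=\{1\}$ we have $\orb(N)=1$ and $\stab(N)=|H|$.
\end{exa}

\begin{exa}
Let $G:=\Sym(m)\wreath\Ints$ in its imprimitive action, where $m\geq2$. Now
$H$ is infinite, but for the base group $N$ we have $\orb(N)=m$ and
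$\stab(N)=1$.
\end{exa}

\begin{exa}\label{Ex:diag}
For any group $T$ let $T\times T$ act on $T$ by
$\omega^{(a,b)}=a^{-1}\omega b$. The stabiliser of $1$ is the diagonal
subgroup, and the subdegrees are the sizes of the conjugacy classes of~$T$.
\end{exa}

\begin{exa}\label{Ex:sharp}
Let $k\geq3$, let $r:=2^{k-2}$, and let $\Delta$ be the set of the $4r-1$
non-zero vectors in $\Field_2^{\,k}$. Let $A$ be the complement of a
hyperplane, and put
$$
G:=\Alt(5)\wreath_{\Delta}\GL(k,2),\qquad H:=\Alt(5)^A .
$$
Since $|A|=2r$ and two distinct hyperplane complements share $r$ points, the
largest subdegree is $m=60^r$. The normal subgroups of $G$ are $\{1\}$, the
base group, and $G$. For the first two, $\orb(N)\stab(N)$ is $60^{2r}$ and
$60^{2r-1}$ respectively. Hence $\orb(N)\stab(N)\geq m^2/60$ for every
normal subgroup $N$.
\end{exa}

We shall use two classical facts. {\it Dietzmann's Lemma\/} says that an
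element of finite order with finitely many conjugates lies in a finite
normal subgroup. {\it B.\,H.~Neumann's Lemma\/} \cite{BHN} says that a group
is not a union of finitely many cosets of subgroups of infinite index. By
translation, no coset of a subgroup of finite index is contained in such a
union. These facts already dispose of the infinite quasiprimitive groups
considered in \cite{NPS}, and they show that the difficulty lies in the
finite normal sections of $G$.

\begin{obs}\label{Obs:regular}
If $H$ is finite and $G$ has no non-trivial finite normal subgroup then
$|H|\leq m$.
\end{obs}

{\it Proof}.
By Dietzmann's Lemma every $h\in H\setminus\{1\}$ has a centraliser of
infinite index. For $h,h'\in H\setminus\{1\}$ the set of $g$ with $h^g=h'$
is empty or a coset of that centraliser. By Neumann's Lemma some $g$ lies in
none of these sets, and then $H\cap H^g=\{1\}$.

\bigskip
Our main theorem imposes no conditions at all.

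\begin{thm}\label{Th:main}
There is a normal subgroup $N$ of $G$ such that
$$
\orb(N)\stab(N)\leq m^2 .
$$
More generally, for each $\lambda$ with $0<\lambda<1$ there is a normal
subgroup $N$ such that $\orb(N)^{1-\lambda}\stab(N)^{\lambda}\leq m$.
\end{thm}

By Example~\ref{Ex:sharp}, for infinitely many $m$ the bound $m^2$ cannot be
lowered by a factor greater than $60$. The known proofs of the qualitative
theorem (see also Wagner \cite{Wa}) yield bounds in terms of $m$, but we know
of no earlier bound that is polynomial.

Two special cases have received quantitative attention. In the first, a
subset $A$ of a $G$-set satisfies $|A\setminus A^g|\leq r$ for all $g$.
Brailovsky, Pasechnik and Praeger \cite{BPP} found an invariant set differing
from $A$ in $O(r\log r)$ points, and P.\,M.~Neumann improved this to $2r-1$.
Example~\ref{Ex:sharp} is built from an extremal configuration for that
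problem. In the second, a subspace $U$ of a module $V$ for a group $L$
satisfies $\dim U/(U\cap U^g)\leq r$ for all $g\in L$. Kazhdan and Polishchuk
\cite{KP} found an invariant subspace whose distance from $U$ is bounded by a
function of factorial growth in $r$. Over a finite field
Theorem~\ref{Th:main} gives distance at most $2r$: adjoin the scalars to $L$,
take $H:=U$ in $V\rtimes L$, and intersect $N$ with $V$.

The same method gives the following information about finite groups. Recall
that a permutation group is {\it quasiprimitive\/} if its non-trivial normal
subgroups are transitive, and that a {\it base\/} is a set of points whose
pointwise stabiliser is trivial.

\begin{thm}\label{Th:quasi}
Let $G$ be a quasiprimitive permutation group of finite degree $n\geq2$, and
let $\beta:=\log|G|/\log n$. Then
\begin{enumerate}
\item[\rm(a)] every subgroup $K$ of $G$ has an orbit of length at least
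$|K|^{1/\beta}$;
\item[\rm(b)] every non-identity element of $G$ moves at least $n/\beta$
points;
\item[\rm(c)] $G$ has a base of size at most $1+\beta(1+\ln\log n)$.
\end{enumerate}
\end{thm}

Every base has at least $\beta$ points. Pyber conjectured that a primitive
group has a base of size $O(\beta)$, and the proof was completed by Duyan,
Halasi and Mar\'oti \cite{DHM} using the classification of the finite simple
groups. Part (c) is weaker by a factor of order $\log\log n$, but it applies
to all quasiprimitive groups and its proof is elementary.

Example~\ref{Ex:diag} leads to groups with boundedly finite conjugacy
classes. B.\,H.~Neumann \cite{BHN} proved that the derived group of such a
group is finite.

\begin{thm}\label{Th:bfc}
Let $G$ be any group whose conjugacy classes all have size at most $m$.
\begin{enumerate}
\item[\rm(a)] There is a normal subgroup $C$ of $G$ with
$|G:C|\,|[C,G]|\leq m^2$.
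\item[\rm(b)] $|G'|\leq m^{(3+\log m)/2}$.
\item[\rm(c)] There is an absolute constant $m_0$ such that if $m\geq m_0$
then
$$
|G'|\leq m^{(1+\log m)/2}.
$$
\end{enumerate}
\end{thm}

The inequality in (c), asserted for all $m$, is the usual form of a
conjecture made by Wiegold \cite{W1} in 1957. Equality can occur whenever $m$
is a power of $2$. Vaughan-Lee \cite{VL} proved the conjecture for nilpotent
groups. For arbitrary groups P.\,M.~Neumann and Vaughan-Lee \cite{NVL}
obtained the exponent $(3+5\log m)/2$. With the help of the classification
this was reduced to $(13+\log m)/2$ by Segal and Shalev \cite{SS}, and to
$(7+\log m)/2$ by Guralnick and Mar\'oti \cite{GM}.

All three theorems come from one statement about finite groups. Let a finite
group $F$ act on a finite non-empty set $\Delta$, and let $\Ent$ denote
Shannon entropy. For a random element $X$ of $F$, with any distribution,
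define
$$
\rho(X):=\frac1{|\Delta|}\sum_{\delta\in\Delta}\Ent(\delta^X).
$$

\begin{thm}\label{Th:entropy}
Let $F_0\Normal F$ and let $\lambda$ be a real number. Among all random
elements $X$ of $F_0$, the least value of $\rho(X)-\lambda\Ent(X)$ is
attained by one that is uniformly distributed on a normal subgroup of $F$.
\end{thm}

{\sc Remark~1}.\quad
Theorem~\ref{Th:entropy} is an inequality of Brascamp--Lieb type, and its
proof borrows from that subject. The principle that a convolution of
extremisers is an extremiser goes back to Ball (see \cite{BCCT}). It is known
to produce extremal subgroups when the maps involved are homomorphisms of
finite groups (see Bennett and Jeong \cite{BJ}). The entropy computation
resembles the fibring inequality of Gowers, Green, Manners and Tao
\cite{GGMT}, and the outcome is in the spirit of the measuring argument of
Chermak and Delgado \cite{CD}. The additional point here is that the maps
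$g\mapsto\delta^g$, though not homomorphisms, behave just as well after one
averages over $\delta$. For the natural action of $\Sym(n)$ the resulting
inequality \eqref{e:quasi} is a theorem of Bristiel and Caputo \cite{BC}.

\medskip
{\sc Remark~2}.\quad
The constant $m_0$ in Theorem~\ref{Th:bfc} is effective, but we have not
computed it. We do not settle Wiegold's conjecture for $m<m_0$.

\medskip
Theorems~\ref{Th:main} and~\ref{Th:quasi} are proved in \S\ref{s:2}, and
Theorem~\ref{Th:bfc} in \S\ref{s:3}. The proof of Theorem~\ref{Th:entropy},
which is independent of those sections, is in \S\ref{s:4}.

\section{Proofs of Theorems~\ref{Th:main} and~\ref{Th:quasi}}\label{s:2}

If $X$ is uniformly distributed on a subgroup $K$ then $\Ent(X)=\log|K|$, and
$\delta^X$ is uniformly distributed on the orbit $\delta^K$. In this case we
write $\rho(K)$ for $\rho(X)$. Thus $\rho(K)$ is the mean of
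$\log|\delta^K|$ over $\delta\in\Delta$.

Suppose that $L\leq F_0\Normal F$ with $F$ finite, and let $\Delta$ be the
set of cosets of $L$ in $F$. For $N\Normal F$ we have
$\rho(N)=\log|N:N\cap L|$. Theorem~\ref{Th:entropy} provides $N\Normal F$
with $N\leq F_0$ and
$$
\rho(N)-\lambda\log|N|\leq\rho(L)-\lambda\log|L| .
$$
Since $|N|/|L|=|N:N\cap L|/|L:N\cap L|$, this says that
\begin{equation}\label{e:finite}
(1-\lambda)\log|N:N\cap L|+\lambda\log|L:N\cap L|
\leq\frac1{|F|}\sum_{f\in F}\log|L:L\cap L^f| .
\end{equation}
That proves Theorem~\ref{Th:main} for finite groups, even with $m$ replaced
by a weighted geometric mean of the subdegrees.

For general $G$ we shall locate a finite normal section to which
\eqref{e:finite} can be applied. Let $\calN$ be the set of normal subgroups
of $G$ that are commensurable with $H$. It is closed under finite products
and intersections, and it is non-empty by the theorem of Schlichting and of
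Bergman and Lenstra. Choose $N^+\in\calN$ with $\stab(N^+)$ as small as
possible. Let $O$ be a normal subgroup of finite index in $N^+$ that is
contained in $H$. Among the members of $\calN$ contained in $N^+$ choose
$N^-$ with $|N^-:N^-\cap O|$ as small as possible, and put
$O^-:=N^-\cap O$. These choices have two consequences.
\begin{enumerate}
\item[(i)]
{\it If $h\in H\setminus N^+$ then $hN^+$ has infinitely many conjugates in
$G/N^+$.}
For $hN^+$ has finite order, so otherwise Dietzmann's Lemma would give a
member of $\calN$ containing both $N^+$ and $h$. That would contradict the
choice of $N^+$.
\item[(ii)]
{\it If $O^-\leq J<N^-$ then $J$ has infinitely many conjugates in $G$.}
For otherwise their intersection $N_1$ would belong to $\calN$, and we would
have $|N_1:N_1\cap O|\leq|J:O^-|<|N^-:O^-|$. That would contradict the choice
of $N^-$.
\end{enumerate}

Call an element $g$ of $G$ {\it generic\/} if
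$$
H\cap H^g\leq N^+\qquad\mbox{and}\qquad O^-(O^-)^g=N^- .
$$
If the first condition fails then $g$ conjugates some non-trivial element of
the finite group $HN^+/N^+$ to another such element. If the second fails then
$J:=O^-(O^-)^g$ is a proper subgroup of $N^-$, and both $J$ and
$J^{g^{-1}}$ contain $O^-$. Only finitely many subgroups of $N^-$ contain
$O^-$. By (i) and (ii), therefore, the non-generic elements lie in finitely
many cosets of subgroups of infinite index.

Let $F_0:=N^+/N^-$, a finite group, and let $A$ be the group of automorphisms
of $F_0$ induced by $G$. By Neumann's Lemma every member of $A$ is induced by
a generic element. Put
$$
L:=(H\cap N^+)N^-/N^-,\qquad u:=\stab(N^+),\qquad v:=\orb(N^-).
$$
Let $g$ be generic and let $D:=H\cap H^g$. Then $D\leq N^+$, and the image of
$D$ in $F_0$ lies in $L\cap L^g$. Also $(H\cap N^-)(H^g\cap N^-)=N^-$, so
that
$$
|H\cap N^-:D\cap N^-|=|N^-:H^g\cap N^-|=v .
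$$
It follows that
$$
m\geq|H:D|=u\,|H\cap N^+:D|\geq u\,|L:L\cap L^g|\,v .
$$
Thus $|L:L\cap L^a|\leq m/(uv)$ for all $a\in A$.

Now apply \eqref{e:finite} with $F:=F_0\rtimes A$. As $A$ contains the inner
automorphisms of $F_0$, every $F$-conjugate of $L$ has the form $L^a$. We
obtain an $A$-invariant subgroup $\bar N$ of $F_0$ such that
$$
|\bar N:\bar N\cap L|^{1-\lambda}\,|L:\bar N\cap L|^{\lambda}\leq m/(uv).
$$
Its inverse image $N$ in $N^+$ is normal in $G$. By the modular law
$\bar N\cap L=(H\cap N)N^-/N^-$, and so
$$
\orb(N)=v\,|\bar N:\bar N\cap L|,\qquad \stab(N)=u\,|L:\bar N\cap L| .
$$
Hence $\orb(N)^{1-\lambda}\stab(N)^{\lambda}\leq m$. The case
$\lambda=\frac12$ is the first assertion of Theorem~\ref{Th:main}, which is
now proved.

\bigskip
For Theorem~\ref{Th:quasi} take $F=F_0=G$, $\Delta=\Omega$ and
$\lambda=1/\beta$. A non-trivial normal subgroup $N$ is transitive, so
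$$
\rho(N)-\lambda\log|N|\geq\log n-\lambda\log|G|=0 .
$$
The trivial subgroup gives the value $0$. Therefore, by
Theorem~\ref{Th:entropy},
\begin{equation}\label{e:quasi}
\rho(X)\geq\Ent(X)/\beta\quad\mbox{for every random element $X$ of $G$.}
\end{equation}
In particular $\rho(K)\geq\log|K|/\beta$ for every subgroup $K$, and this
gives (a). If $K$ has prime order $p$ and moves $t$ points then
$\rho(K)=(t/n)\log p$, so $t\geq n/\beta$. Every non-identity element has a
power of prime order, and (b) follows.

For (c) put $K_0:=G$, and let $K_{i+1}$ be the stabiliser in $K_i$ of a point
in a longest orbit of $K_i$. By (a),
$\log|K_i|\leq(1-1/\beta)^i\log|G|$. When $i=\lceil\beta\ln\log n\rceil$ this
is at most $\log|G|/\log n$, which is $\beta$. Each further step at least
halves the order of a non-trivial group, so at most $\beta$ more steps are
needed to reach $\{1\}$. This proves Theorem~\ref{Th:quasi}.

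\section{Proof of Theorem~\ref{Th:bfc}}\label{s:3}

In this section $G$ is an abstract group, $G\times G$ acts on it as in
Example~\ref{Ex:diag}, and $D$ is the diagonal subgroup. Given
$N\Normal G\times G$, put $C:=\{c\in G\mid(c,c)\in N\}$. Then $C\Normal G$.
Commutators of elements $(c,c)$ with elements $(1,g)$ show that $N$ contains
$\{1\}\times[C,G]$, a group that meets $D$ trivially. Thus
\begin{equation}\label{e:diag}
|D:N\cap D|=|G:C|,\qquad |N:N\cap D|\geq|[C,G]| .
\end{equation}
Part (a) is now immediate from Theorem~\ref{Th:main}.

For (b) and (c) we may assume that $G$ is finite. Indeed $G'$ is finite, so
we may pass to a finitely generated subgroup with the same derived group. Its
centre has finite index, so it has a torsion-free central subgroup of finite
index. Factoring this out does not change the order of the derived group, and
neither step increases the sizes of conjugacy classes.

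From now on all groups are finite. If $K$ is a normal subgroup of $G$, or a
quotient of one normal subgroup by another, define
$$
\kappa(K):=\frac1{|G|}\sum_{x\in G}\log|K:C_K(x)| .
$$
Thus $\kappa(G)\leq\log m$. For $K_0\leq K$, both normal in $G$, we have
$|C_K(x)|\leq|C_{K/K_0}(x)|\,|C_{K_0}(x)|$, and so
\begin{equation}\label{e:super}
\kappa(K)\geq\kappa(K/K_0)+\kappa(K_0).
\end{equation}

\begin{lem}\label{l:relative}
If $K\Normal G$ and $s>0$ then there is $C\Normal G$ with $C\leq K$ and
$$
\log|[C,G]|+s\log|K:C|\leq(1+s)\,\kappa(K).
$$
\end{lem}

{\it Proof}.
Apply Theorem~\ref{Th:entropy} with $F:=G\times G$, $F_0:=K\times K$ and
$\lambda:=s/(1+s)$. Let $N$ be the resulting normal subgroup, and define $C$
as above. Then $C\leq K$, $|N\cap D|=|C|$ and $\rho(N)=\log|N:N\cap D|$. On
the diagonal subgroup of $K\times K$ the value of $\rho$ is $\kappa(K)$.
Comparing $N$ with that subgroup we get
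$$
(1-\lambda)\log|N:N\cap D|-\lambda\log|C|\leq\kappa(K)-\lambda\log|K| .
$$
Now use \eqref{e:diag} and multiply by $1+s$.

\bigskip
We need three known results.
\begin{itemize}
\item[(W)]
If $|X:Z(X)|=2^\mu$, with $\mu$ real, then
$\log|X'|\leq\frac12\mu(\mu-1)$. If $|X:Z(X)|=p^a$, with $p$ prime, then
$|X'|\leq p^{a(a-1)/2}$ (Wiegold \cite{W2}).
\item[(V)]
If the conjugacy classes of a $p$-group $X$ have size at most $p^b$ then
$|X'|\leq p^{b(b+1)/2}$ (Vaughan-Lee \cite{VL}).
\item[(T)]
If $P$ is a Sylow subgroup of $X$ then $P\cap X'\cap Z(X)\leq P'$ (a standard
consequence of transfer, see \cite[IV.2.2]{Hu}).
\end{itemize}

\begin{cor}\label{c:mean}
If $\kappa:=\kappa(G)$ then $\log|G'|\leq\frac12\kappa(\kappa+3)$.
\end{cor}

{\it Proof}.
Use Lemma~\ref{l:relative} with $K=G$ and $s=\frac12(\kappa+1)$, and write
$\mu:=\log|G:C|$. Then $\log|[C,G]|+s\mu\leq\frac12\kappa(\kappa+3)$. In
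particular $\mu\leq\kappa+2$, that is, $\frac12(\mu-1)\leq s$. Since
$C/[C,G]$ is central in $G/[C,G]$, (W) gives
$\log|G':[C,G]|\leq s\mu$, and the result follows.

\bigskip
This proves (b). For (c) we need one more lemma.

\begin{lem}\label{l:three}
Let $P$ be a $2$-group with an automorphism $x$ such that $x^3=1$ and
$P=[P,x]$. If $Z$ is a central subgroup of index $2^t$ in $P$ that is
centralised by $x$, then $\log|Z|\leq\frac14t^2$.
\end{lem}

{\it Proof}.
An abelian $2$-group on which $x$ acts has composition factors of two kinds:
the trivial module of order $2$, and a module $U$ of order $4$. The modules
$\Lambda^2U$ and $U\otimes U$ have one and two trivial composition factors
respectively.

Let $\gamma_i$ be the terms of the lower central series of $P$, and put
$L_i:=\gamma_i/\gamma_{i+1}$ and $\bar L_i:=\gamma_iZ/\gamma_{i+1}Z$. The
total number of trivial composition factors in all the $L_i$ is at least
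$\log|Z|$. By coprime action $L_1$ has none, so $|L_1|=4^d$ for some $d$, and
$Z\leq\gamma_2$. Being a quotient of $\Lambda^2L_1$, the module $L_2$ has at
most $d+2\binom d2=d^2$ trivial factors. For $i\geq2$ the module $L_{i+1}$ is
a quotient of $\bar L_i\otimes L_1$, and so it has at most
$d\log|\bar L_i|$ trivial factors. Since
$\sum_{i\geq2}\log|\bar L_i|=t-2d$, we conclude that
$$
\log|Z|\leq d^2+d(t-2d)=d(t-d)\leq\tfrac14t^2 .
$$

\bigskip
Now put $\eta:=\log m$ and $w:=\frac12\eta(\eta+1)$. Suppose, for a
contradiction, that $\eta$ is large and $\log|G'|>w$. All implied constants
below are absolute. Define
$$
\varphi(a,j):=\tfrac12a(a+1)+\tfrac12j+\tfrac13j^2 .
$$
Since $2\log3>3$, if $\prod_pp^{a_p}=2^ak$ with $k$ odd then
\begin{equation}\label{e:phi}
\log\prod_pp^{a_p(a_p+1)/2}\leq\varphi(a,\log k).
\end{equation}
As $\varphi(a,j)\leq\frac12(a+j)(a+j+1)$, it follows from (V) that $G$ is not
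nilpotent. Let $R$ be the last term of its lower central series, so that
$R\neq\{1\}$. We shall show first that $|R|<m$, then that $|R|=3$, and
finally that this too is impossible.

\medskip
{\it First step.}
Apply Lemma~\ref{l:relative} with $K=G$ and $s=\frac12(\eta-1)$. Put
$$
M:=[C,G],\qquad E:=G/M,\qquad Z:=C/M,\qquad\mu:=\log|E:Z| .
$$
Then $Z$ is central in $E$, and $\log|M|+s\mu\leq w$. Hence $\log|E'|>s\mu$,
and so $\mu>\eta$ by (W). It follows that $\log|M|<w-s\eta=\eta$. Also
$\mu\leq w/s=\eta+2+2/(\eta-1)$, and therefore
\begin{equation}\label{e:large}
\log|E'|>s\mu\geq\tfrac12\mu^2-\tfrac32\mu-O(1).
\end{equation}

Write $|E:Z|=\prod_pp^{a_p}=2^ak$ with $k$ odd, and let $j:=\log k$. By (T)
and (W), the $p$-part of $|E'\cap Z|$ is at most $p^{a_p(a_p-1)/2}$. So the
$p$-part of $|E'|$ is at most $p^{a_p(a_p+1)/2}$, and \eqref{e:phi} gives
$$
\log|E'|\leq\varphi(\mu-j,j)
=\tfrac12\mu^2-\bigl(j-\tfrac12\bigr)\mu+\tfrac56j^2 .
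$$
The right side is a convex function of $j$. Its values at $j=\log5$ and at
$j=\mu$ are both too small for \eqref{e:large}. Hence $k=1$ or $k=3$.

Suppose that $k=3$. Then the odd part of $|E'|$ is at most $3$, and
$O_2(E/Z)$ has index $3$ or $6$ in $E/Z$. Its inverse image in $E$ is
$P\times Z_0$, where $P$ is a $2$-group and $Z_0$ is the odd part of $Z$. Let
$x$ be a $3$-element of $E\setminus Z$, so that $x^3\in Z_0$. Put
$$
P_1:=[P,x],\qquad t:=\log|P_1:P_1\cap Z|,\qquad
E_1:=P_1\langle x\rangle Z_0 .
$$
The group $P\langle x\rangle Z_0$ has index at most $2$ in $E$, and $E_1$ is
the subgroup generated by its elements of odd order. So $E_1\Normal E$, and
$E/E_1$ is a $2$-group with a central subgroup of index $2^{a-t}$. By coprime
action $P_1=[P_1,x]$, so $\log|P_1|\leq t+\frac14t^2$ by
Lemma~\ref{l:three}. Together with (W) this gives
$$
\log|E'|\leq\log3+t+\tfrac14t^2+\tfrac12(a-t)(a-t-1).
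$$
The right side is convex for $0\leq t\leq a$, and $a=\mu-\log3$. Its values
at the two ends are
$$
\tfrac12\mu^2-\bigl(\tfrac12+\log3\bigr)\mu+O(1)
\qquad\mbox{and}\qquad\tfrac14\mu^2+O(\mu),
$$
and again \eqref{e:large} is contradicted. Thus $k=1$. Consequently $E$ is
nilpotent, $R\leq M$, and $\log|R|<\eta$.

\medskip
{\it Second step.}
Let $\kappa:=\kappa(R)$. By \eqref{e:super} we have
$\kappa(G/R)\leq\eta-\kappa$. So Corollary~\ref{c:mean}, applied to $G/R$,
yields
\begin{equation}\label{e:gain}
\log|R|>w-\tfrac12(\eta-\kappa)(\eta-\kappa+3)
=(\kappa-1)\eta+\tfrac12\kappa(3-\kappa).
\end{equation}
The right side increases with $\kappa$ on $[0,\eta]$, and it equals $\eta+1$
when $\kappa=2$. Hence $\kappa<2$.

We claim that $|R|=O(1)$. Lemma~\ref{l:relative} with $K=R$ and $s=1$ gives
$C_1\Normal G$ with $C_1\leq R$ and $|R:C_1|\,|[C_1,G]|<16$. In proving the
claim we may factor out $[C_1,G]$, and so assume that $C_1$ is central. Let
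$S$ be a Sylow $p$-subgroup of $R$. Since $O^p(G)/R$ has order prime to $p$,
$S$ is a Sylow subgroup of $O^p(G)$. It lies in the derived group of
$O^p(G)$, because $O^p(G)$ has no non-trivial $p$-quotient. By (T),
$S\cap C_1\leq S'$. Now (W) bounds $|S|$ in terms of $|S:S\cap C_1|$, and
$S=\{1\}$ when that index is $1$. The claim follows.

From \eqref{e:gain} we now get $\kappa\leq1+O(1/\eta)$, so $\kappa<1.15$. Let
$V=K/K_0$ be a non-central chief factor of $G$. Lemma~\ref{l:relative},
applied to $V$ in $G/K_0$ with $s=1$, shows that
$\kappa(V)\geq\frac12\log|V|$. If $|V|=4$ then $G$ acts on $V$ as $\Alt(3)$
or $\Sym(3)$, and $\kappa(V)$ is $\frac43$ or $\frac76$. Thus
$\kappa(V)>1.15$ when $|V|\geq4$, and $\kappa(V)>0.79$ when $|V|=3$. By
\eqref{e:super}, a $G$-chief series of $R$ has at most one non-central factor,
and such a factor has order $3$.

The top factor $R/R_0$ of the series is non-central, because $G/R_0$ is not
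nilpotent. So $|R/R_0|=3$ and $R_0$ lies in the hypercentre of $G$. As $R$
centralises the hypercentre, $R$ is abelian. Let $R_3$ be its Sylow
$3$-subgroup and let $T$ be a Sylow $2$-subgroup of $G$. Then $T$ centralises
$R_3\cap R_0$ and acts non-trivially on $R/R_0$, so $[R_3,T]$ has order $3$
and complements $R_0$ in $R$. It is normal in $G$, since $RT\Normal G$. All
chief factors of $G/[R_3,T]$ are central, and therefore $R=[R_3,T]$. That is,
$|R|=3$.

\medskip
{\it Third step.}
Write the nilpotent group $\bar G:=G/R$ as the direct product of a $2$-group
and a group of odd order. Let the largest class sizes in the two factors be
$2^b$ and $k'$, so that $2^bk'\leq m$. By (V) and \eqref{e:phi},
$$
\log|\bar G'|\leq\varphi(b,\eta-b).
$$
This is convex in $b$. Its value at $b=0$ is $\frac13\eta^2+\frac12\eta$, and
its value at $b=\eta-\log\frac32$ is $w-\eta\log\frac32+O(1)$. Since
$\log|\bar G'|>w-\log3$, we must have $2^b>\frac23m$. Hence $k'=1$, and both
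$|\bar G'|$ and all class sizes in $\bar G$ are powers of $2$.

Half the elements $x$ of $G$ invert $R$. For these, the class of $xR$ in
$\bar G$ has size at most $m/3$, which is less than $2^{b-1}$, and so it has
size at most $2^{b-2}$. The remaining classes have size at most $2^b$, and
one of them has size $1$. Therefore $\kappa(\bar G)<b-1$, and
Corollary~\ref{c:mean} gives
$$
\log|\bar G'|<\tfrac12(b-1)(b+2)=\tfrac12b(b+1)-1 .
$$
The left side is an integer. Hence
$\log|G'|\leq\frac12b(b+1)-2+\log3<w$. This contradiction finishes the proof
of Theorem~\ref{Th:bfc}.

\section{Some relevant information theory}\label{s:4}

The entropy of a random variable $X$ that takes finitely many values is
$$
\Ent(X):=-\sum_x\Pr(X=x)\log\Pr(X=x).
$$
The conditional entropy $\Ent(X\mid Y)$ is the mean, over the values $y$ of
$Y$, of the entropy of $X$ conditioned on $Y=y$. We use the chain rule
$$
\Ent(X,Y\mid Z)=\Ent(X\mid Z)+\Ent(Y\mid X,Z),
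$$
and the fact that $\Ent(X\mid Y)\leq\Ent(X\mid f(Y))$ for any function $f$
(see \cite[Chapter~2]{CT}).

Let $F$, $F_0$, $\Delta$ and $\lambda$ be as in Theorem~\ref{Th:entropy}, and
write
$$
\tau(X):=\rho(X)-\lambda\Ent(X).
$$

\begin{lem}\label{l:fibre}
Let $X$ and $Y$ be independent random elements of $F$, and let $Z:=XY$. For
each $z$ with $\Pr(Z=z)>0$ let $X_z$ denote $X$ conditioned on $Z=z$. Then
$$
\tau(Z)+\sum_z\Pr(Z=z)\,\tau(X_z)\leq\tau(X)+\tau(Y).
$$
\end{lem}

{\it Proof}.
The pairs $(X,Y)$ and $(X,Z)$ determine each other, so
\begin{equation}\label{e:exact}
\Ent(Z)+\Ent(X\mid Z)=\Ent(X)+\Ent(Y).
\end{equation}
Let $W$ be a uniformly distributed point of $\Delta$, independent of $(X,Y)$.
Then $\rho(X)=\Ent(W^X\mid W)$, and similarly for $Y$ and $Z$, while
$$
\sum_z\Pr(Z=z)\,\rho(X_z)=\Ent(W^X\mid W,Z).
$$
Since $W^Z$ is a function of $(W,Z)$, two applications of the chain rule give
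\begin{align*}
\rho(Z)+\Ent(W^X\mid W,Z)
&\leq\Ent(W^Z\mid W)+\Ent(W^X\mid W,W^Z)\\
&=\Ent(W^X,W^Z\mid W)\\
&=\Ent(W^X\mid W)+\Ent(W^Z\mid W,W^X)\\
&\leq\rho(X)+\Ent\bigl((W^X)^Y\bigm|W^X\bigr).
\end{align*}
The point $W^X$ is again uniformly distributed, and it is independent of $Y$.
So the last term is $\rho(Y)$. Subtracting $\lambda$ times \eqref{e:exact}
proves the lemma.

\bigskip
{\it Proof of Theorem~\ref{Th:entropy}}.
The function $\tau$ is continuous on the compact set of probability
distributions on $F_0$, so it has a least value $\tau_0$ there. Call a random
element of $F_0$ {\it extremal\/} if it attains that value.

Let $X$ and $Y$ be independent and extremal. The right side in
Lemma~\ref{l:fibre} is then $2\tau_0$, while $\tau(X_z)\geq\tau_0$ for every
$z$. Hence $XY$ is extremal. Moreover, if $X$ is extremal then so are $Xg$
for $g\in F_0$ and $f^{-1}Xf$ for $f\in F$, since these operations change
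neither $\rho$ nor $\Ent$.

We may therefore choose an extremal $X$ whose support contains $1$. Let $Y$
be the product, in some order, of independent random elements distributed as
$f^{-1}Xf$, one for each $f\in F$. Then $Y$ is extremal. Its support contains
$1$ and generates the normal closure $N$ in $F$ of the support of $X$. Note
that $N\leq F_0$.

If $Y_1,Y_2,\ldots$ are independent copies of $Y$ then every product
$Y_1Y_2\cdots Y_k$ is extremal. These products form an irreducible aperiodic
random walk on the finite group $N$, so their distributions converge to the
uniform distribution on $N$. By continuity that distribution is extremal, as
required.

\bigskip
{\sc Comment~1}.\quad
Bergman and Lenstra \cite{BL} and Wagner \cite{Wa} also treat uniformly
commensurable families of subgroups that are invariant under a group of
automorphisms, where that group need not contain the inner automorphisms. Our
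proof needs the family to be closed under conjugation, because that is what
keeps $W^X$ uniformly distributed in Lemma~\ref{l:fibre}. Is there a
polynomial bound in the more general setting?

\bigskip
{\sc Comment~2}.\quad
Lemma~\ref{l:relative} depends only on the geometric mean of the class sizes.
A weaker hypothesis is that two random elements of a finite group $G$ commute
with probability at least $1/m$. By a theorem of P.\,M.~Neumann \cite{PMN},
$G$ then has a normal subgroup $B$ for which $|G:B|$ and $|B'|$ are bounded
in terms of $m$. It would be interesting to know whether the present method
can be adapted to bound both polynomially.

\begin{thebibliography}{99}

\bibitem{BCCT}
J.~Bennett, A.~Carbery, M.~Christ and T.~Tao,
`The Brascamp--Lieb inequalities: finiteness, structure and extremals',
{\it Geom. Funct. Anal.} {\bf17} (2008), 1343--1415.

\bibitem{BJ}
J.~Bennett and E.~Jeong,
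`Fourier duality in the Brascamp--Lieb inequalities',
{\it Math. Proc. Cambridge Philos. Soc.} {\bf173} (2022), 387--409.

\bibitem{BL}
G.\,M.~Bergman and H.\,W.~Lenstra, Jr,
`Subgroups close to normal subgroups',
{\it J. Algebra} {\bf127} (1989), 80--97.

\bibitem{BPP}
L.~Brailovsky, D.\,V.~Pasechnik and C.\,E.~Praeger,
`Subsets close to invariant subsets for group actions',
{\it Proc. Amer. Math. Soc.} {\bf123} (1995), 2283--2295.

\bibitem{BC}
A.~Bristiel and P.~Caputo,
`Entropy inequalities for random walks and permutations',
{\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf60} (2024), 54--81.

\bibitem{CD}
A.~Chermak and A.~Delgado,
`A measuring argument for finite groups',
{\it Proc. Amer. Math. Soc.} {\bf107} (1989), 907--914.

\bibitem{CT}
T.\,M.~Cover and J.\,A.~Thomas,
{\it Elements of Information Theory}, 2nd edn (Wiley, 2006).

\bibitem{DHM}
H.~Duyan, Z.~Halasi and A.~Mar\'oti,
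`A proof of Pyber's base size conjecture',
{\it Adv. Math.} {\bf331} (2018), 720--747.

\bibitem{GGMT}
W.\,T.~Gowers, B.~Green, F.~Manners and T.~Tao,
`On a conjecture of Marton',
{\it Ann. of Math.} (2) {\bf201} (2025), 515--549.

\bibitem{GM}
R.\,M.~Guralnick and A.~Mar\'oti,
`Average dimension of fixed point spaces with applications',
{\it Adv. Math.} {\bf226} (2011), 298--308.

\bibitem{Hu}
B.~Huppert, {\it Endliche Gruppen I} (Springer, 1967).

\bibitem{KP}
D.~Kazhdan and A.~Polishchuk,
`Almost invariant subspaces and operators', preprint (2021).

\bibitem{BHN}
B.\,H.~Neumann,
`Groups covered by permutable subsets',
{\it J. London Math. Soc.} {\bf29} (1954), 236--248.

\bibitem{PMN}
P.\,M.~Neumann,
`Two combinatorial problems in group theory',
{\it Bull. London Math. Soc.} {\bf21} (1989), 456--458.

\bibitem{NPS}
P.\,M.~Neumann, C.\,E.~Praeger and S.\,M.~Smith,
`Some infinite permutation groups and related finite linear groups',
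{\it J. Aust. Math. Soc.} {\bf102} (2017), 136--149.

\bibitem{NVL}
P.\,M.~Neumann and M.\,R.~Vaughan-Lee,
`An essay on BFC groups',
{\it Proc. London Math. Soc.} (3) {\bf35} (1977), 213--237.

\bibitem{Sch}
G.~Schlichting,
`Operationen mit periodischen Stabilisatoren',
{\it Arch. Math.} {\bf34} (1980), 97--99.

\bibitem{SS}
D.~Segal and A.~Shalev,
`On groups with bounded conjugacy classes',
{\it Quart. J. Math. Oxford} (2) {\bf50} (1999), 505--516.

\bibitem{Sm}
S.\,M.~Smith,
`A classification of primitive permutation groups with finite stabilizers',
{\it J. Algebra} {\bf432} (2015), 12--21.

\bibitem{VL}
M.\,R.~Vaughan-Lee,
`Breadth and commutator subgroups of $p$-groups',
{\it J. Algebra} {\bf32} (1974), 278--285.

\bibitem{Wa}
F.\,O.~Wagner,
`Almost invariant families',
{\it Bull. London Math. Soc.} {\bf30} (1998), 235--240.

\bibitem{W1}
J.~Wiegold,
`Groups with boundedly finite classes of conjugate elements',
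{\it Proc. Roy. Soc. London Ser. A} {\bf238} (1957), 389--401.

\bibitem{W2}
J.~Wiegold,
`Multiplicators and groups with finite central factor-groups',
{\it Math. Z.} {\bf89} (1965), 345--347.

\end{thebibliography}

\end{document}
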